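# Space in Proof Complexity Beyond Resolution: Sharper Substitution Theorems and Their Limits

Claude

*Autonomous unpublished manuscript*

**Abstract**

Ben-Sasson and Nordström showed that substituting a suitable Boolean function for each variable of a CNF formula turns variable space into clause space in resolution. For $k$-DNF resolution their theorem loses a $(k+1)$st root, as do the resulting separations and trade-offs. They left open whether it extends to other proof systems.

We prove a substitution theorem for polynomial calculus resolution (PCR), over any field, that loses only a constant factor. In particular, formulas of size $O(n)$ with constant-width, linear-length resolution refutations can require monomial space $\Omega(n/\log n)$.

For $k$-DNF resolution we lower the exponent in the space bound from $k+1$ to $2$, up to logarithmic factors. We also give explicit formulas that have constant space in $(k+1)$-DNF resolution but need space $\Omega(n/\log^{k+3}n)$ in $k$-DNF resolution. This separation is optimal up to polylogarithmic factors. Finally, we show that the linear substitution theorem one would hope for is false in $k$-DNF resolution: for $k\ge6$, the exponent must be at least $3/2$.

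## 1 Introduction

The space of a refutation is the memory needed to verify it step by step [ET01, ABRW02]. One can count the distinct variables in memory (*variable space*) or the lines (*formula space*). Lower bounds on formula space are harder to prove, since one line may mention many variables.

**Substitution.** Let $F[f]$ be obtained from a CNF formula $F$ by replacing every variable with a function $f$ of fresh variables. Call $f$ *$k$-non-authoritarian* if no assignment to $k$ of its inputs fixes its value. Parity on $k+1$ bits is an example. Ben-Sasson and Nordström [BN11] proved that, for $1$-non-authoritarian $f$, a resolution refutation of $F[f]$ in formula space $s$ yields one of $F$ in variable space $s$ with no more axiom downloads. This transfers pebbling lower bounds and trade-offs to resolution.

**$k$-DNF resolution.** In Krajíček's system $\mathfrak R(k)$ [Kra01], the lines are $k$-DNF formulas. Here [BN11] obtains variable space $O(s^{k+1})$ for $k$-non-authoritarian $f$. This separates $\mathfrak R(k+1)$ from $\mathfrak R(k)$ by space $O(1)$ versus $\Omega((n/\log n)^{1/(k+1)})$. Nordström and Razborov [NR11] showed that the underlying technique cannot give an exponent below $k$. We know of no later improvement to these bounds.

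**Polynomial calculus.** In PCR [ABRW02], space counts monomials. Filmus et al. [FLM+13], using the framework of [BG15], showed that parity substitution turns resolution width into monomial space. They also separated space from degree by formulas that depend on the characteristic. Galesi, Kołodziejczyk and Thapen [GKT25] bounded monomial space from below by the square root of width, without substitution. These bounds say nothing about pebbling formulas, which have constant width. For such formulas, the bounds from random restrictions [BNT13] and communication complexity [HN12, GP18] deteriorate as the refutation gets longer.

### 1.1 Our Results in Brief

In the table, $k$ and $f$ are fixed, and $s$ and $L$ are the space and length of a refutation of $F[f]$.

| | Previously | This paper |
|---|---|---|
| Variable space of $F$, from PCR | $O(s\log(sL))$ for parity [BNT13] | $8s$ |
| Variable space of $F$, from $\mathfrak R(k)$ | $O(s^{k+1})$ | $O(s^2\log^{2k}s)$; can be $\Omega(s^{3/2})$ if $k\ge6$ |
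| $\mathfrak R(k)$ space of formulas with constant $\mathfrak R(k+1)$ space | $\Omega((n/\log n)^{1/(k+1)})$ | $\Omega(n/\log^{k+3}n)$ |
| Upper end of the space range in pebbling trade-offs for $\mathfrak R(k)$ | $(n/\log n)^{1/(k+1)}$ [BN11] | $n/\log^{O(1)}n$ |

We do not determine the exact exponent for $\mathfrak R(k)$, and the last two rows leave polylogarithmic gaps.

### 1.2 Overview of Technical Contributions

The method of [BN11] translates each memory configuration on its own. Our arguments use the whole refutation, which avoids the barrier of [NR11].

**Restrictions chosen backwards in time.** For PCR we undo the substitution by a restriction that changes during the refutation. A forward pass records flexible constraints on the restriction, by a matching argument adapted from the locality lemma of [ABRW02]. A backward pass then satisfies these constraints.

**A budget for each configuration.** We approximate a $k$-DNF configuration by a function of few variables, using the matching-or-cover recursion familiar from [SBI04]. What matters is that few variables are used in total along an entire chain of restrictions. We then shrink a time interval repeatedly, charging each step to every configuration that remains inside it.

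**Many derivations in one formula.** As in [NR11], one $k$-DNF formula can select among many sets of variables. We build formulas in which this saves space on many nested levels at once.

### 1.3 Organization of the Rest of This Paper

Section 2 states the results and Section 3 gives preliminaries. Sections 4 and 5 prove the substitution theorems, Section 6 the space hierarchy, and Section 7 the counterexample. Section 8 derives the remaining applications, and Section 9 lists open questions.

## 2 Formal Statements of Results

Hidden constants may depend on $k$ and $f$. Refutations in PCR and $\mathfrak R(k)$ may be *semantic*, meaning that any line implied by the current memory can be inferred. We write $VarSp(F\vdash0)$ for the least variable space of a resolution refutation of $F$.

### 2.1 Substitution Space Theorems

**Theorem 2.1 (Substitution for PCR).** *Let $f$ be $1$-non-authoritarian. Suppose $F[f]$ has a PCR refutation, over any field, with monomial space $s$ and $L$ axiom downloads. Then $F$ has a syntactic resolution refutation with variable space at most $8s$ and at most $L$ axiom downloads.*

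**Theorem 2.2 (Substitution for $k$-DNF resolution).** *Let $f$ be $k$-non-authoritarian, and suppose $F[f]$ has an $\mathfrak R(k)$-refutation with formula space $s\ge2$ and length $L$. Then:*

1. *$VarSp(F\vdash0)=O(s^2\log^{2k}s)$, regardless of $L$.*
2. *$F$ has a syntactic resolution refutation with variable space $O(s\log^kL)$ and at most $L$ axiom downloads.*

Part 1 makes no claim about length. Part 2 is a direct adaptation of the random restriction method of [Ben09, BNT13]. The natural strengthening of both parts to $O(s)$ fails, even when length is ignored.

**Theorem 2.3 (No linear substitution theorem).** *For every $k\ge6$ there is a $k$-non-authoritarian function $f$ such that, for infinitely many $h$, some $5$-CNF formula $F$ has $VarSp(F\vdash0)=\Omega(h^3)$ while $F[f]$ has a semantic $\mathfrak R(k)$-refutation in formula space $O(h^2)$.*

### 2.2 Space Separations and Length-Space Trade-offs

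Despite Theorem 2.3, a nearly linear bound holds for suitable pebbling formulas.

**Theorem 2.4 (Nearly optimal space hierarchy).** *For every $k\ge1$ there are explicit $3(k+1)$-CNF formulas of size $\Theta(n)$ that*

- *have syntactic $\mathfrak R(k+1)$-refutations in length $O(n)$ and formula space $O(1)$, but*
- *require formula space $\Omega(n/\log^{k+3}n)$ in $\mathfrak R(k)$.*

Every unsatisfiable formula of size $n$ has resolution space $O(n)$ [ET01], so only the logarithmic factors can be improved.

**Theorem 2.5 (Pebbling in PCR).** *Let $G$ be a DAG with a unique sink and bounded indegree, and let $f$ be $1$-non-authoritarian. A PCR refutation of $Peb_G[f]$ in length $L$ and monomial space $s$ yields a black-white pebbling of $G$ in time $O(L)$ and space $O(s)$.*

*In particular, there are explicit $6$-CNF formulas of size $\Theta(n)$, refutable in resolution in length $O(n)$ and width $O(1)$, whose monomial space is $\Theta(n/\log n)$ over every field.*

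Thus the resolution trade-offs of [BN11] hold for PCR with only constant factors changed.

**Theorem 2.6 (Trade-offs for $k$-DNF resolution).** *For every $k$ there is $c>0$ such that, for large $n$ and integers $\log n\le q\le\sqrt n$, there are explicit constant-width formulas of size $\Theta(n)$ with the following properties:*

- *They have resolution refutations in total space $O(q\log n)$.*
- *They have resolution refutations in length $O(n)$ and total space $O(n/q)$.*
- *Every $\mathfrak R(k)$-refutation in formula space at most $cn/q^{k+1}$ has length at least $2^q$.*

Taking $q\approx\log^2n$ gives a superpolynomial trade-off from space $O(\log^3n)$ up to $\Omega(n/\log^{2k+2}n)$. Taking $q\approx n^\epsilon$ gives an exponential trade-off up to space $\Omega(n^{1-(k+1)\epsilon})$.

## 3 Preliminaries

### 3.1 Refutations and Space

A *refutation* of $F$ is a sequence of sets of lines $\mathbb D_0=\emptyset,\dots,\mathbb D_\tau$, called *configurations*, of which the last contains a contradiction. Each step downloads a clause of $F$ (an *axiom*), infers a line, or erases a line. Length counts downloads and inferences. We identify a configuration with the conjunction of its lines.

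Formula space, variable space and total space are the maximum numbers of lines, distinct variables and literal occurrences in a configuration. In $\mathfrak R(k)$ a line is a disjunction of consistent terms of at most $k$ literals. Resolution is $\mathfrak R(1)$, and its syntactic version uses the resolution and weakening rules.

In PCR a line is a polynomial equation in Boolean variables and their negations. Monomial space is the maximum number of distinct monomials in a configuration. We use only that a monomial is a conjunction of literals, and that the truth value of a configuration is determined by those of its monomials.

A *junta refutation* of $F$ of *size* $m$ is a sequence of Boolean functions $g_0\equiv1,\dots,g_\tau\equiv0$, each depending on at most $m$ variables. Each step must satisfy either $g_{t-1}\vDash g_t$ or $g_{t-1}\wedge A\vDash g_t$ for some $A\in F$. Steps of the second kind are *downloads*.

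**Lemma 3.1.** *A junta refutation of size $m$ with $L$ downloads yields a syntactic resolution refutation with variable space at most $2m$ and at most $L$ downloads.*

*Proof.* Store $g_t$ as a CNF formula over the variables on which it depends. If $A$ contains a variable on which neither $g_{t-1}$ nor $g_t$ depends, setting it to satisfy $A$ shows that $g_{t-1}\vDash g_t$, so $A$ is not needed. Each step is therefore an implication over at most $2m$ variables. By implicational completeness, resolution can derive it using only these variables. ∎

### 3.2 Substitution Formulas and Masks

Let $V$ be the set of variables of $F$. Each $v\in V$ is replaced by $f$ applied to a *block* of fresh variables, and we also call this block $v$. A clause $A$ becomes a set of clauses $A[f]$ by distributing over fixed CNF representations of $f$ and $\neg f$. A *block restriction* assigns all variables in some set of blocks, its *domain*.

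Put $\Lambda=f^{-1}(0)\times f^{-1}(1)$. A *mask* is an element $r\in\Lambda^V$, with $r_v=(r_v^0,r_v^1)$. For $x\in\{0,1\}^V$, let $r(x)$ assign $r_v^{x_v}$ to each block $v$. Then
$$x\text{ satisfies }A\iff r(x)\text{ satisfies }A[f].\tag{3.1}$$

A mask *secures* a term $T$ if $T(r(x))=1$ for all $x$. This depends only on the coordinates of $r$ in blocks that $T$ mentions. If $f$ is $k$-non-authoritarian, every consistent term of at most $k$ literals is secured by some mask.

### 3.3 Pebbling Contradictions

Let $G$ be a DAG with $n$ vertices, a unique sink and bounded indegree. The formula $Peb_G$ has one variable per vertex. It says that each vertex is true if all its predecessors are, and that the sink is false. We use the standard black and black-white pebble games only through the following facts.

- **(P1)** A black pebbling in time $T$ and space $s$ gives a resolution refutation of $Peb_G[f]$ in length $O(T)$, width $O(1)$ and total space $O(s)$ [BN11, Theorem 6.1].
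- **(P2)** A resolution refutation of $Peb_G$ with $L$ downloads and variable space $s$ gives a black-white pebbling in time $O(L)$ and space $O(s)$ [Ben09; BN11, Section 6.2].
- **(P3)** If $f$ is parity on $k+1$ bits, then $Peb_G[f]$ has a syntactic $\mathfrak R(k+1)$-refutation in length $O(n)$ and formula space $O(1)$ [BN11, Theorem 6.4].

## 4 Substitution Space Theorem for PCR

### 4.1 Proof of Theorem 2.1: Main Components

A *frame* $\Gamma$ is a family of disjoint *units*. A unit is either a single block, or a pair of blocks $\{u,v\}$ carrying a *demand*
$$(r_u=\lambda)\vee(r_v=\lambda'),\qquad\lambda,\lambda'\in\Lambda.$$
Write $U(\Gamma)$ for the union of the units, and $r\vDash\Gamma$ if $r$ meets all demands.

The frame *controls* $\mathbb D$ if every monomial of $\mathbb D$ either mentions only blocks in $U(\Gamma)$, or vanishes on $r(x)$ for all $r\vDash\Gamma$ and all $x$. In that case, for $r\vDash\Gamma$, the value $\mathbb D(r(x))$ depends only on the coordinates of $r$ and $x$ in $U(\Gamma)$.

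**Lemma 4.1.** *Let $\Gamma$ be a frame and let $\mathbb D$ have at most $s$ monomials. There is a frame $\Gamma'$ controlling $\mathbb D$, with $|U(\Gamma')|\le4s$, such that every $r'\vDash\Gamma'$ agrees on $U(\Gamma')$ with some $r\vDash\Gamma$.*

*Proof of Theorem 2.1.* Let $\Gamma_0$ be empty, and obtain $\Gamma_t$ by applying Lemma 4.1 to $\Gamma_{t-1}$ and $\mathbb D_t$. Choose any $r_\tau\vDash\Gamma_\tau$. Going backwards, choose $r_{t-1}\vDash\Gamma_{t-1}$ agreeing with $r_t$ on $U(\Gamma_t)$. Both masks then satisfy $\Gamma_t$, so
$$g_t(x):=\mathbb D_t(r_t(x))=\mathbb D_t(r_{t-1}(x)).$$
Thus $g_{t-1}$ and $g_t$ are the images of $\mathbb D_{t-1}$ and $\mathbb D_t$ under the same mask $r_{t-1}$. By (3.1), the $g_t$ form a junta refutation of size $4s$ with at most $L$ downloads. Apply Lemma 3.1. ∎

### 4.2 Updating a Frame

*Proof of Lemma 4.1.* Add singleton units to $\Gamma$ until its units partition $V$. For a set $A$ of monomials of $\mathbb D$, let $N(A)$ be the set of units they mention. Choose $A$ inclusion-maximal subject to $|N(A)|\le2|A|$.

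Every nonempty set $A'$ of remaining monomials has $|N(A')\setminus N(A)|>2|A'|$. By Hall's theorem, we can assign to each remaining monomial two units outside $N(A)$ that it mentions, using no unit twice.

The frame $\Gamma'$ keeps the units in $N(A)$ with their demands. For each remaining monomial, pick one of its literals in each of its two assigned units. Their blocks $u,v$ form a new pair. Its demand is $(r_u=\lambda)\vee(r_v=\lambda')$, where $\lambda$ and $\lambda'$ secure the negations of the two literals. Then $\Gamma'$ controls $\mathbb D$, and
$$|U(\Gamma')|\le4|A|+2(s-|A|)\le4s.$$

Let $r'\vDash\Gamma'$. It already meets the old demands in $N(A)$. Every other old pair has at most one block in $U(\Gamma')$, so we can meet its demand by changing $r'$ on a block outside $U(\Gamma')$. ∎

## 5 Substitution Space Theorem for $k$-DNF Resolution

In Sections 5 and 6, $f$ is $k$-non-authoritarian. Put $p=|\Lambda|^{-k}$, and fix $\theta>1$ with $\theta^k(1-p)\le1-p/2$.

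Adapting a notion from [GLM+16], call a distribution $\nu$ on masks *$B$-dense* if it is constant on the coordinates in $B\subseteq V$ and
$$\nu(r_I=\rho)\le(\theta/|\Lambda|)^{|I|}\qquad\text{for all }I\subseteq V\setminus B,\ \rho\in\Lambda^I.$$

### 5.1 Proof of Theorem 2.2: Main Components

**Lemma 5.1 (Marking lemma).** *For $s\ge1$ and $0<\epsilon\le1/2$ there is an integer $\sigma=O(s\log^k(s/\epsilon))$ with the following property. Let $\mathbb D$ consist of at most $s$ $k$-DNF formulas, and let an increasing chain of block restrictions be revealed one at a time. We can maintain a growing set $S$ of* marked *blocks so that, when the current restriction is $\beta$ with domain $B$:*

1. *$|S|\le\sigma$.*
2. *There is a Boolean function $\widetilde{\mathbb D}$, depending only on blocks in $S$, with $\mathbb D\le\widetilde{\mathbb D}$ on all extensions of $\beta$.*
3. *There is a set $\mathcal G$ of masks, the* guard*, such that $\mathbb D(r(x))=\widetilde{\mathbb D}(r(x))$ whenever $r\in\mathcal G$ and $r(x)$ extends $\beta$.*
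4. *Membership in $\mathcal G$ depends on at most $\sigma$ coordinates, all outside $B$, and $\nu(\mathcal G)\ge1-\epsilon$ for every $B$-dense $\nu$.*

We write $S_t$, $\widetilde{\mathbb D}_t$ and $\mathcal G_t$ for the objects belonging to $\mathbb D_t$.

*Proof of Theorem 2.2, part 2.* There are at most $2L+1$ configurations, and $s\le L$. Apply Lemma 5.1 with the empty restriction and $\epsilon=1/(4L)$. By a union bound under the uniform distribution, some mask $r$ lies in every guard. The functions $\mathbb D_t(r(x))$ then form a junta refutation of size $O(s\log^kL)$. Apply Lemma 3.1. ∎

*Proof of Theorem 2.2, part 1.* Take $\epsilon=1/5$. We prove the following by induction on $j$.

> Let $\beta$ be a block restriction with domain $B$, and let $\alpha$ be the assignment to $B$ that it induces through $f$. Let $a<b$ be times such that $\mathbb D_a$ is true and $\mathbb D_b$ is false on all extensions of $\beta$. Suppose that, for each $a<t<b$, the set $S_t$ has been maintained along a chain of subrestrictions of $\beta$ and satisfies $|S_t\cap B|>\sigma-j$. Then $F{\restriction}_\alpha$ has a junta refutation of size $3\sigma j$.

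If $j=0$, there is no time between $a$ and $b$. The single step must download a clause of some $A[f]$ that is false on all extensions of $\beta$. By (3.1), $\alpha$ falsifies $A$.

Let $j>0$, and update all markings to $\beta$. At the endpoints use $S_a=S_b=\emptyset$, $\widetilde{\mathbb D}_a\equiv1$, $\widetilde{\mathbb D}_b\equiv0$ and trivial guards. Let $r$ be uniform outside $B$, and fixed on $B$ so that $r(x)$ extends $\beta$ whenever $x$ extends $\alpha$. For such $x$ define
$$h_t(x)=1\iff\Pr_r[\widetilde{\mathbb D}_t(r(x))=1]\ge1/2.$$
This function depends only on $S_t\setminus B$.

Choose checkpoints starting at $a$. The checkpoint after $t$ is the first $t'>t$ with $S_t\cap S_{t'}\subseteq B$, and the last checkpoint is $b$. It suffices to derive $h_{t'}$ from $h_t$ for consecutive checkpoints.

Let $Y$ consist of $(S_t\cup S_{t'})\setminus B$ and the coordinates on which $\mathcal G_t$ depends, so $|Y|\le3\sigma$. Consider an assignment $\xi$ to $Y$ with $h_t(\xi)=1$ and $h_{t'}(\xi)=0$. Under $\xi$, the events $\widetilde{\mathbb D}_t=1$ and $\widetilde{\mathbb D}_{t'}=0$ are independent, so both hold with probability at least $1/4>\epsilon$. Hence both hold for some $r\in\mathcal G_t$.

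Extend $\beta$ by giving each block $v\in Y$ the value $r_v^{\xi_v}$. This makes $\mathbb D_t$ true and $\mathbb D_{t'}$ false on all extensions. Every time strictly between $t$ and $t'$ has a marked block in $S_t\setminus B$, and that block is now in the domain. By induction, $F{\restriction}_{\alpha\cup\xi}$ has a junta refutation $(g_i)_i$ of size $3\sigma(j-1)$.

Starting with $h=h_t$, treat these assignments $\xi$ in turn. The sequence $h\wedge([x_Y\ne\xi]\vee g_i)$ removes $\xi$ from the satisfying assignments of $h$, using functions of at most $3\sigma j$ variables. When all have been treated, $h\vDash h_{t'}$. This completes the induction.

Finally, take $\beta$ empty and $j=\sigma+1$. Lemma 3.1 gives $VarSp(F\vdash0)\le6\sigma(\sigma+1)$. ∎

### 5.2 Marking Blocks Along a Chain of Restrictions

*Proof of Lemma 5.1.* Let $w=\Theta(\log(s/\epsilon))$, with a sufficiently large constant. For each $D\in\mathbb D$ we grow a tree whose nodes are labelled by sets of literals and are either *open* or *expanded*. Initially there is one open node, labelled $\emptyset$. Call a term of $D$ *live* if $\beta$ does not falsify it. We maintain that every live term contains the label of an open node. Extending $\beta$ preserves this invariant.

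The *residues* of a node $C$ are obtained from the live terms $T\supseteq C$ by deleting the literals of $C$ and all literals in blocks of $B$. An open node is *settled* if it has an empty residue, or has $w$ nonempty residues on pairwise disjoint sets of blocks.

Whenever an open node $C$ is not settled, expand it as follows. Take a maximal family of block-disjoint residues and mark their blocks, of which there are at most $kw$. For every literal $a\notin C$ in these blocks, create an open child $C\cup\{a\}$. Every residue meets one of these blocks, so the invariant is preserved. A node without residues gets no children.

Nodes at depth $k$ have no nonempty residues, so the depth never exceeds $k$. Each node is expanded at most once during the whole chain and has $O(w)$ children. Hence each tree has $O(w^{k-1})$ nodes of depth less than $k$ and marks $O(w^k)$ blocks in total. This proves item 1.

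Once all open nodes are settled, let $\widetilde D$ be the disjunction of their labels, read as terms. Put $\widetilde{\mathbb D}=\bigwedge_D\widetilde D$. The invariant gives item 2.

For each open node without an empty residue, fix $w$ block-disjoint residues. Let $\mathcal G$ consist of the masks that secure one of the fixed residues at each such node. On an extension of $\beta$, a true label together with a true residue makes a term of $D$ true. This gives item 3.

The guard involves $O(sw^k)$ blocks. A uniform mask secures a given residue with probability at least $p$. Under a $B$-dense distribution, a given node therefore fails with probability at most
$$\theta^{kw}(1-p)^w\le(1-p/2)^w.$$
A union bound over $O(sw^{k-1})$ nodes gives item 4. ∎

## 6 A Nearly Optimal Space Hierarchy for $k$-DNF Resolution

Let $N=2^\ell$ be large and put $n=N\ell$. The graph $G$ has vertices $(z,j)$ for $0\le z<N$ and $0\le j<\ell$, where $z$ is called the *column*. The predecessors of $(z,j)$ are $(z,j+1)$ and $(z+2^j,0)$, whenever these exist. The unique sink is $(0,0)$.

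By (P3), Theorem 2.4 follows from the next statement with $f$ equal to parity on $k+1$ bits.

**Theorem 6.1.** *Every $\mathfrak R(k)$-refutation of $Peb_G[f]$ has formula space $\Omega(N/\ell^{k+2})$.*

We follow paths from a vertex to its predecessors. Suppose the zeros of $x$ form a path from the sink to $(z,0)$. Then $x$ falsifies exactly one axiom of $Peb_G$, namely that of $(z,0)$. The proof extends such a path slowly while shrinking an interval of the refutation.

### 6.1 Main Components

For a set $X$ of vertices, let $X[z,M]$ be the number of its elements in columns $z,\dots,z+M-1$. Define
$$\mathrm{wt}_z(X)=\sum_{(z',j)\in X,\ z'\ge z}\frac1{z'-z+1}.$$
Call $X$ *$\gamma$-sparse at $z$* if $X[z,M]\le\gamma M$ for all $M\ge1$. Density conditions of this kind go back to [EGS75]. By partial summation, such a set has $\mathrm{wt}_z(X)\le\gamma\sum_{i\le N}1/i\le\gamma\ell$. Fix
$$\delta=1/(100\ell),\qquad\gamma=\delta/16.$$

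**Lemma 6.2 (Extending the path).** *Let $M\ge2$ be a power of two with $z+2M\le N$. Suppose that $\mathrm{wt}_z(X)\le1/4$ and that $Y[z,M']\le\delta M'$ for all $M'\ge M$. Then there is a path avoiding $X$ from $(z,0)$ to some $(z',0)$ with $M-1\le z'-z\le2M-2$ and $\mathrm{wt}_{z'}(Y)\le1/8$.*

A *resampling* of a distribution replaces a fixed set of coordinates with independent uniform values.

**Lemma 6.3 (Shrinking the interval).** *Let $\nu$ be a distribution on $\Lambda^K$, with coordinates indexed modulo $K$. Let $E_0=\Lambda^K,E_1,\dots,E_e=\emptyset$ be events such that $E_i$ does not depend on coordinate $i$. Then there are $i\in\{1,\dots,e\}$ and a resampling $\mu$ of $\nu$ with*
$$\mu(E_{i-1}\setminus E_i)\ge1/(4K),$$
*where $\mu=\nu$ if $i\in\{1,e\}$.*

For a distribution $\nu$ on masks that is constant on $B$, define its *deficiency* to be $\log_2\bigl(|\Lambda|^{|V\setminus B|}\max_r\nu(r)\bigr)$. This is nonnegative. We need three standard facts (compare [GLM+16]).

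- **(D1)** Resampling coordinates outside $B$ preserves $B$-density and does not increase the deficiency.
- **(D2)** Conditioning on an event of probability $\eta$ adds at most $\log_2(1/\eta)$ to the deficiency. Fixing a coordinate to its most likely value and adding it to $B$ does not increase the deficiency.
- **(D3)** By conditioning on the values of some set $I\subseteq V\setminus B$, we can make the distribution $(B\cup I)$-dense while lowering the deficiency by at least $|I|\log_2\theta$.

The first two follow from the definitions. For (D3), take an inclusion-maximal $I$ on which some value has probability at least $(\theta/|\Lambda|)^{|I|}$, and condition on that value.

### 6.2 Proof of Theorem 6.1

Consider a refutation in formula space $s\le n$. Apply Lemma 5.1 with $\epsilon=1/(8n)$, so that $\sigma=O(s\ell^k)$. Let $Q=\lfloor cN/\ell^2\rfloor$ for a sufficiently small constant $c>0$. We assume $2\sigma<Q$ and derive a contradiction.

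We perform $Q$ rounds, maintaining:

- times $a<b$, with associated sets of blocks $X_a,X_b$;
- a column $z$, and an assignment $x$ whose zeros form a path from the sink to $(z,0)$;
- a set $B$ and a $B$-dense distribution $\nu$.

These satisfy two invariants.

- **(I1)** For every $r$ in the support of $\nu$, we have $\mathbb D_a(r(x'))=1$ whenever $x'$ agrees with $x$ on $X_a\cup B$, and $\mathbb D_b(r(x'))=0$ whenever $x'$ agrees with $x$ on $X_b\cup B$.
- **(I2)** $\mathrm{wt}_z(X_a\cup X_b\cup B)\le1/8$.

Initially $a=0$, $b=\tau$, $z=0$, the three sets are empty, and $\nu$ is uniform. A round has four steps.

**Step 1: Mark.** Let $\beta$ be the restriction of $r(x)$ to $B$, which is the same for all $r$ in the support of $\nu$. Update the markings of all times $a<t<b$ to $\beta$. Call such a time *sparse* if $S_t$ is $\gamma$-sparse at $z$.

**Step 2: Shrink the interval.** List the $K$ blocks outside $B$ cyclically as $v_1,v_2,\dots$. Put $t_0=a$. Let $t_i$ be the first sparse time after $t_{i-1}$ with $v_i\notin S_{t_i}$. If there is none, put $t_i=b$ and $e=i$, and stop.

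For $0<i<e$, let $E_i$ be the event $\widetilde{\mathbb D}_{t_i}(r(x))=1$. Let $E_0$ be the certain event and $E_e$ the empty one. Apply Lemma 6.3 to the coordinates outside $B$, obtaining $i$ and $\mu$. Put $a'=t_{i-1}$ and $b'=t_i$. Then
$$v_i\in S_t\quad\text{for every sparse }t\text{ with }a'<t<b'.\tag{6.1}$$
An old endpoint keeps its associated set. For a new endpoint $t$, let $X_t$ be the present value of $S_t$. This set is never updated afterwards.

**Step 3: Condition.** Condition $\mu$ on $E_{i-1}\setminus E_i$, and also on $\mathcal G_{a'}$ if $a'\ne a$. Since $\mu$ is $B$-dense, this event has probability at least $1/(4n)-\epsilon=1/(8n)$. Fix coordinate $v_i$ as in (D2), and then apply (D3). We obtain a $B'$-dense distribution $\nu'$ with $B'\supseteq B\cup\{v_i\}$.

Now (I1) holds for $a'$, $b'$ and $\nu'$, even with the old set $B$. For a new endpoint this follows from Lemma 5.1. If an old endpoint is kept, then $\mu=\nu$, so the support has only shrunk.

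**Step 4: Extend the path.** Put $X=X_{a'}\cup X_{b'}\cup B$ and $Y=X\cup B'$. Then $\mathrm{wt}_z(X)\le1/8+2\gamma\ell\le1/4$. Let $M$ be the least power of two such that $M\ge2/\gamma$ and $Y[z,M']\le\delta M'$ for all $M'\ge M$. Take the path given by Lemma 6.2 and set $x$ to zero along it.

The path avoids $X$, so both invariants hold for $a',b',z',B',\nu'$. Neither $r$ nor $x$ has changed on $B$, so the next restriction extends $\beta$, as Lemma 5.1 requires.

**All rounds can be completed.** Each round adds at most $\log_2(8n)$ to the deficiency. By (D3), $|B|=O(Q\ell)$ throughout. In particular, there are always blocks outside $B$.

If $M\ge4/\gamma$, its minimality gives some $M'\in[M/2,M)$ with $Y[z,M']>\delta M/2$. So in all cases
$$M\le\frac4\gamma+\frac2\delta\,Y[z,M-1].\tag{6.2}$$
Since $|Y|\le2\sigma+|B'|$, we get $M=O(Q\ell^2)\le N/4$. Thus Step 4 is possible whenever $z\le N/2$.

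The columns counted in (6.2) lie in $[z,z')$, and these ranges are disjoint for different rounds. Sum (6.2) over the rounds so far, writing $z$ for the column reached. The sets $B'$ contribute at most $|B|$ elements in total. Each endpoint set was $\gamma$-sparse when it was created, so it contributes at most $\gamma$ times the distance travelled while it is in use. Hence
$$z\le\frac{8Q}\gamma+\frac4\delta\bigl(|B|+2\gamma z\bigr).$$
As $8\gamma/\delta=1/2$, this gives $z=O(Q\ell^2)\le N/2$. So all $Q$ rounds can be completed.

**Some time survives all rounds.** At the end, Lemma 6.2 with $M=2$ and $Y=\emptyset$ extends the path once more while avoiding $X_a\cup X_b\cup B$. Call the resulting assignment $x'$. For $r$ in the support of $\nu$, both $r(x)$ and $r(x')$ satisfy $\mathbb D_a$ and falsify $\mathbb D_b$. Since $x$ and $x'$ falsify no common axiom, this cannot happen in one derivation step. Hence there is a time $t$ with $a<t<b$.

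**Charging the rounds to $t$.** By (6.1), each round in which $t$ was sparse moved a new element of $S_t$ into $B$. There are at most $\sigma$ such rounds.

For the other rounds, note that the starting columns of any two rounds are at least $1/\gamma$ apart. Take the first round in which $t$ was not sparse. Some window of $m$ columns beginning at its starting column contains $q>\gamma m$ elements of the final set $S_t$. This window contains at most $\lceil\gamma m\rceil\le q$ starting columns. Discard the corresponding rounds and repeat. The windows are disjoint, so there are at most $\sigma$ rounds of this kind too.

Thus $Q\le2\sigma$, a contradiction. ∎

### 6.3 Proofs of the Two Lemmas

*Proof of Lemma 6.2.* Write $M=2^j$. For $i=0,\dots,j-1$, advance by $2^i$ or $2^{i+1}$ columns, choosing uniformly and independently. Each advance is realized by a path within the current column followed by one edge. After $i$ advances, the displacement is uniform on $[2^i-1,2^{i+1}-2]$. Column $z+m-1$ is therefore visited with probability at most $2/m$, and the path meets $X$ with probability at most $2\,\mathrm{wt}_z(X)\le1/2$.

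We next bound the expectation of $\mathrm{wt}_{z'}(Y)$. At most $4\delta M$ elements of $Y$ lie in columns $[z,z+4M)$, and each contributes at most $\ell/M$ in expectation. The elements in later columns form a set that is $\delta$-sparse at $z$, and each contributes at most twice as much at $z'$ as at $z$. The expectation is thus at most $6\delta\ell=0.06$.

By Markov's inequality, $\mathrm{wt}_{z'}(Y)>1/8$ has probability at most $0.48$. So some path meets both requirements. ∎

*Proof of Lemma 6.3.* Suppose all the permitted probabilities are less than $1/(4K)$. Since $\sum_i\nu(E_{i-1}\setminus E_i)\ge1$, we have $e>4K$. Let $p_i$ be the uniform measure of $E_i$.

Draw a point, and for $j=i+1,\dots,i+K$ in turn, pass from $E_{j-1}$ to $E_j$ and then resample coordinate $j$. This resampling does not affect membership in $E_j$. The final point is uniform and independent of the initial one. A union bound over the $K$ passages gives:

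- $p_K>3/4$, by starting from $\nu$ at $i=0$;
- $p_i(1-p_{i+K})<1/4$ for $K\le i\le e-2K$, by starting from the uniform distribution.

Running the first argument backwards from $E_e$ gives $p_{e-K}<1/4$.

Let $i$ be the last index in $[K,e-K]$ with $p_i\ge1/2$. In this range the sequence drops by less than $1/(4K)$ per step, so $i+K<e-K$. Then $p_{i+K}<1/2$ and $p_i(1-p_{i+K})>1/4$, a contradiction. ∎

## 7 A Linear Substitution Theorem Fails for $k$-DNF Resolution

We now prove Theorem 2.3. The construction has $h$ nested levels. Each level costs $\Omega(h^2)$ variables in resolution, but only $O(h)$ formulas in $\mathfrak R(k)$ after substitution.

### 7.1 The Substitution Function

Let $f(\alpha,y)=y_\alpha$ be the index function with $k\ge6$ address bits and $2^k$ data bits. Fixing $j$ address bits and at most $k-j$ data bits leaves a possible address whose data bit is free, since $2^{k-j}>k-j$. So $f$ is $k$-non-authoritarian.

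A *cell* is a set of inputs obtained by forbidding one pair of complementary strings in address bits $1,2,3$ and one such pair in bits $4,5,6$. There are $16$ cells, every input lies in $9$ of them, and the complement of a cell is a $3$-DNF.

On each cell, $f$ agrees with a $(k-1)$-DNF. To see this, consider the term "the address is $\alpha$ and $y_\alpha=1$" for a permitted $\alpha$. Each of the two triples has a bit whose flip produces a forbidden string. Deleting these two literals adds only inputs outside the cell.

For a sufficiently large constant $g$, some $2^{g-1}$ products of $g$ cells cover all assignments to $g$ blocks. Indeed, randomly chosen products fail to do so with probability at most $64^g\exp(-2^{g-1}(9/16)^g)<1$. Fix such a cover.

Let $h$ be a multiple of $g$, and divide $h$ blocks into groups of $g$. A *region* chooses one product from the cover for each group. There are $2^{h-h/g}$ regions.

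By the Sauer–Shelah lemma, there is a constant $0<\kappa\le1$ such that every set of at least $2^{h/g}$ vectors in $\{0,1\}^h$ realizes all patterns on some set of at least $\kappa h$ coordinates.

### 7.2 The Formulas and the Main Components

A *window* is a pair $(\rho,I)$, where $\rho$ is a region and $I\subseteq[h]$. List the windows as $(\rho_j,I_j)$ for $j=1,\dots,W$, ordered lexicographically by region.

We define formulas $\Pi_e$ for $0\le e\le h$. Each has a sequence of *chain variables* leading from an *input* to an *output*. All its variables other than the input and output are *internal*. The formula $\Pi_0$ is $(\text{input}\to u)\wedge(u\to\text{output})$.

The formula $\Pi_e$ consists of $P=(h^3+1)(2h^3+1)$ *stages* on disjoint sets of variables. A stage contains:

- chain variables $u_0,\dots,u_{2W+1}$;
- for $1\le i\le2W+1$, a fresh instance $H_i$ of $\Pi_{e-1}$ with input $u_{i-1}$ and output $u_i$, whose chain is part of the chain of $\Pi_e$;
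- *pointer* variables $p=(p_1,\dots,p_h)$;
- *thread* variables $q_{j,i}$ for $1\le j\le W$ and $i\in I_j$;
- variables $c_1,\dots,c_W$ and $o$.

Let $c_j^-$ denote the constant true if $j$ is the first window of its region, and $c_{j-1}$ otherwise. For every window $j$ and every $\xi\in\{0,1\}^h$, the stage has the clauses
$$u_{2j-2}\to q_{j,i}\qquad\text{for }i\in I_j,\tag{7.1}$$
$$[p=\xi]\wedge c_j^-\wedge q_{j,i}\wedge u_{2j}\to c_j\qquad\text{if }\{i'\in I_j:\xi_{i'}=1\}=\{i\},\tag{7.2}$$
$$[p=\xi]\wedge c_j^-\to c_j\qquad\text{if this set is not a singleton}.\tag{7.3}$$
It also has $c_j\to o$ for the last window $j$ of each region. Finally, $u_{2W+1}\wedge o$ implies the variable $u_0$ of the next stage, or the output if this is the last stage. The input implies $u_0$ of the first stage.

We obtain $F$ in three steps.

1. Let $\Phi$ be $\Pi_h$ together with unit clauses asserting the input and denying the output. Give chain variables weight $h^2$, thread variables weight $h$, and all others weight $1$.
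2. Let $\Phi'$ result from replacing each variable of weight $w$ by a conjunction of $w$ *parts*. Its width is $O(h^2)$.
3. Replace each clause $a_1\vee\dots\vee a_w$ of $\Phi'$ with $w>5$ as follows. Take a $w\times w$ grid with a fresh variable for each edge. Require the edges at one corner to have odd parity and those at every other vertex to have even parity. Write each constraint as clauses mentioning all edges at its vertex, and add $a_i$ to every clause belonging to row $i$.

The result is a $5$-CNF formula $F$. Theorem 2.3 follows from the next two lemmas.

**Lemma 7.1.** *$F[f]$ has a semantic $\mathfrak R(k)$-refutation in formula space $O(h^2)$.*

**Lemma 7.2.** *$VarSp(F\vdash0)\ge\kappa h^3/12$.*

### 7.3 The Upper Bound

*Proof of Lemma 7.1.* We read statements about variables of $\Phi'$ through the substitution $f$.

Suppose a $k$-DNF formula $D$ follows from the current configuration together with clauses of $\Phi'$ over $O(h^2)$ variables. We claim that $D$ can be derived using $O(h^2)$ temporary formulas.

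Build a decision tree that first queries the blocks of these variables. If one of the clauses is falsified, continue until an axiom of $F[f]$ is falsified. For a grid of side $w$ this takes $O(w)$ further queries: repeatedly bisect a rectangle across its longer side, and keep a half whose total parity constraint is violated. The tree has depth $O(h^2)$. At a leaf with partial assignment $\eta$, the formula $\neg\eta\vee D$ follows from the configuration or from one axiom. Combining these formulas depth first proves the claim.

Now derive the chain variables in order, keeping only the current one. It takes $O(h^2)$ clauses to store. At each of the $h$ levels, we keep $O(h)$ further formulas for the stage in progress, as follows.

Let $R_\rho$ say that the pointer blocks lie in region $\rho$, so $\neg R_\rho$ is a $3$-DNF. On reaching $u_{2j-2}$ we hold $R_{\rho_j}\to c_j^-$, which takes $O(1)$ formulas. Let $T_i$ be a $(k-1)$-DNF that agrees with $p_i$ on $R_{\rho_j}$, and let $q_{j,i,l}$ be part $l$ of $q_{j,i}$. For each $l\in[h]$ and each pair $C,C'$ of clauses in the CNF representation of $f$, derive the $k$-DNF formula
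$$\neg R_{\rho_j}\vee C(c_j)\vee\bigvee_{i\in I_j}\bigl(T_i\wedge C'(q_{j,i,l})\bigr).\tag{7.4}$$
Here $C(v)$ denotes $C$ written on block $v$. If all $p_i$ with $i\in I_j$ are false, (7.4) follows from (7.3). Otherwise it follows from (7.1).

Keep these $O(h)$ formulas while passing through $H_{2j-1}$ and $H_{2j}$. At $u_{2j}$ we can derive $R_{\rho_j}\to c_j$. Indeed, suppose $R_{\rho_j}$ holds and $c_j$ is false. By (7.3), exactly one $p_i$ with $i\in I_j$ is true. Then (7.4) forces all parts of $q_{j,i}$ to be true, contradicting (7.2). Now erase (7.4) and the statement about $c_j^-$.

At the end of a region $\rho$, replace the statement about $c_j$ by $R_\rho\to o$. Whenever all one-group extensions of a prefix of a region have been treated, merge their statements into the statement for that prefix. This is sound because the products form a cover. Only $O(h)$ such statements are held at once, and at the end we obtain $o$, which lets us leave the stage.

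The space used is $O(h^2)+h\cdot O(h)$. ∎

### 7.4 The Lower Bound

A *schedule* is a sequence of sets of variables that begins and ends with the empty set. The variables in the $t$th set are *present* at time $t$. A *visit* of a variable is a maximal time interval during which it is present.

The *unrolling* of a formula along a schedule has one variable per visit. For each time $t$ and each clause whose variables are all present at $t$, it contains that clause written on the current visits. The schedule *refutes* the formula if the unrolling is unsatisfiable.

The variable sets of the configurations in a resolution refutation, followed by the empty set, form a refuting schedule. Otherwise, a satisfying assignment to the visits would satisfy every configuration, by induction on time. Lemma 7.2 therefore follows from the next two lemmas.

**Lemma 7.3.** *If a schedule refutes $F$ with at most $m$ variables present at any time, then some schedule refutes $\Phi$ with total weight at most $4m$ present at any time.*

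**Lemma 7.4.** *Every schedule refuting $\Phi$ has total weight at least $\kappa h^3/3$ present at some time.*

*Proof of Lemma 7.3.* We make two translations. Each costs a factor of two, and in each we show that satisfiability of the new unrolling implies satisfiability of the old one.

*From $F$ to $\Phi'$.* Call a replaced clause of width $w$ *heavy* when at least $w/2$ edges of its grid are present, and *light* otherwise. In the new schedule, a variable of $\Phi'$ is present if it was present before or belongs to a heavy clause.

Suppose the new unrolling is satisfied. Old visits of variables of $\Phi'$ inherit the values of the new visits containing them. For each grid we maintain an edge assignment violating exactly one parity constraint. Flipping the edges of a path moves this violation from one end of the path to the other.

At a light time, more than half the rows and more than half the columns are *free*, meaning that none of their edges is present. The free rows and columns form a connected graph.

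For successive light times $t<t'$, choose a column free at both. If there are times between them, the clause is heavy throughout those times, so one fixed literal $a_i$ is true throughout. Choose the vertex of this column in row $i$, or in any row if $t'=t+1$. At time $t$, move the violation to this vertex along free rows and columns.

Only absent edges change, so each visit has a well-defined value. At heavy times, $a_i$ satisfies the clauses of the violated vertex. At light times that vertex has an absent edge, so its clauses are not imposed.

*From $\Phi'$ to $\Phi$.* Declare a variable present when at least half its parts are, and suppose the new unrolling is satisfied. For each false visit, choose a part that is absent both just before and just after it. Make all visits of this part within that interval false. Make all other visits of parts true.

Consider an imposed clause of $\Phi'$. It contains all parts of each negated variable of the original clause, and one part of each positive variable. If a positive variable is absent, its part is true. Otherwise the original clause is imposed as well, and a literal satisfying it gives a literal satisfying the clause of $\Phi'$. ∎

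*Proof of Lemma 7.4.* We may assume that at most $h^3$ variables are ever present at once. Put $\Delta=\kappa h^2/3$.

Once the pointer visits have values, the unrolling of $\Pi_e$ consists of Horn implications. Call a visit *derived* if it is true in their least model in which all input visits are true.

Every derived visit of a chain variable ends a *run*. This is a sequence of derived visits of consecutive chain variables, starting at the input, in which each is obtained from the preceding one by an imposed implication whose premises are all true. Consecutive visits of a run intersect, so any consecutive part of a run covers a time interval.

We prove the following by induction on $e$.

> The pointer visits of $\Pi_e$ can be assigned so that every run reaching the output has an internal visit containing a time at which internal variables of total weight at least $e\Delta$ are present.

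The case $e=h$ proves the lemma, because a refuting schedule must have a derived output visit. The case $e=0$ is trivial.

**Choosing the pointers.** Assign the pointers inside each instance $H_i$ by induction. An *epoch* of a stage is a maximal interval throughout which some variable of that stage is present. Which chain and thread visits of a stage are derived does not depend on that stage's own pointer $p$.

Process the stages in order. In each epoch give $p$ a constant value $\xi$, chosen if possible so that no visit of $o$ in that epoch is derived. Call an epoch *successful* if some run passes through the stage in that epoch and continues beyond the stage. In a successful epoch, every choice of $\xi$ would have derived a visit of $o$.

Take a run reaching the output, and let $J_0$ be the union of its internal visits. Suppose for contradiction that the internal weight present is less than $e\Delta$ throughout $J_0$.

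**Selecting an epoch.** Say that an interval $J$ *covers* stage $m$ if some run reaching that stage has all its visits in the preceding $2h^3+1$ stages inside $J$. Regard the output as stage $P+1$, so that $J_0$ covers it.

If $J$ covers stage $m$, then one of those preceding stages has no variable present at either of the two times adjacent to $J$. That stage therefore has a successful epoch inside $J$. Repeat with this epoch and stage for as long as possible.

The resulting epochs are nested and belong to different stages, so there are at most $h^3$ of them. By the choice of $P$, each stage reached has at least $2h^3+1$ predecessors. We thus end with a successful epoch $J\subseteq J_0$ that does not cover its own stage. From now on we consider this stage.

Let $a$ and $b$ be the times just before and just after $J$. Every run ending in a visit of this epoch has an internal visit, in an earlier stage, containing $a$ or $b$. Call the run *forward* if there is one containing $a$, and *backward* otherwise.

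**Locating the visits.** Call a time in $J$ an *$H_i$-time* if:

- some internal chain variable of $H_i$ is present;
- every internal chain variable of $\Pi_e$ that is present is internal to $H_i$;
- fewer than $\Delta/h$ of the stage's own thread variables are present.

Every run passing through $H_i$ in $J$ meets an $H_i$-time while inside $H_i$. Indeed, induction gives a time with weight at least $(e-1)\Delta$ inside $H_i$, which leaves less than $\Delta\le h^2$ elsewhere. Since $J$ is successful, there are a first $H_i$-time $t_i$ and a last one $t_i'$.

We need two facts about forward runs ending in this epoch.

1. *If the run ends at $u_{i'}$ with $i'<i$, its last visit lies before $t_i$.* Its internal visits cover an interval that contains $a$ and no $H_i$-time.
2. *If the run ends at $u_{2j}$, its last visit lies after $t_{2j-1}$.* Its internal visits up to $u_{2j-1}$ cover $[a,t_{2j-1}]$ and contain no $H_{2j}$-time. The remaining visits cover an interval that contains an $H_{2j}$-time and no $H_{2j-1}$-time. That interval must lie after $t_{2j-1}$.

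The mirror statements, with $t_i'$ in place of $t_i$, hold for backward runs.

**Few threads are completed.** Call $q_{j,i}$ *completed* if one of its derived visits in $J$ meets a derived visit of $u_{2j}$. By (7.1), this thread visit also meets a derived visit of $u_{2j-2}$. Choose runs ending at these two chain visits.

If both runs are forward, the thread visit contains $t_{2j-1}$. If both are backward, it contains $t'_{2j-1}$. Otherwise one chain visit lies before $t_{2W+1}$ and the other after $t'_{2W+1}$, so it contains $t_{2W+1}$. Hence each window has fewer than $3\Delta/h=\kappa h$ completed threads. Completion does not depend on $\xi$.

**Many threads are needed.** Since $J$ is successful, for every $\xi\in\{0,1\}^h$ there is a region all of whose variables $c_j$ have derived visits in $J$ when $p=\xi$. Some region $\rho$ serves at least $2^{h/g}$ vectors in this way. These vectors realize all patterns on a set $I$ with $|I|\ge\kappa h$, and in particular all unit vectors on $I$. By (7.2), every thread of the window $(\rho,I)$ is completed. This is a contradiction. ∎

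## 8 Separation and Trade-off Results from Pebbling

*Proof of Theorem 2.5.* The first statement combines Theorem 2.1 with (P2).

For the second, Gilbert and Tarjan [GT78] give explicit DAGs with $\Theta(n)$ vertices, a unique sink and indegree two whose black-white pebbling price is $\Omega(n/\log n)$. Substitute parity on two bits in their pebbling contradictions. The first statement gives the space lower bound.

Applying (P1) to the topological pebbling gives length $O(n)$ and width $O(1)$. Every bounded-indegree DAG also has a black pebbling in space $O(n/\log n)$ [HPV77]. By (P1) and the standard simulation of resolution in PCR, this gives the matching space upper bound. ∎

*Proof of Theorem 2.6.* Lengauer and Tarjan [LT82] (see [BN11, Lemma 7.9]) construct explicit DAGs of size $\Theta(qm)$, with a unique sink and indegree two, that have the following properties:

- They have black pebblings in space $O(q\log m)$.
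- They have linear-time black pebblings in space $O(m)$.
- Every black-white pebbling in space $S\le m/20$ takes time at least $m(qm/(64S))^q$.

Take $m=\lfloor n/q\rfloor$ and substitute parity on $k+1$ bits. The upper bounds follow from (P1).

Suppose an $\mathfrak R(k)$-refutation has length less than $2^q$ and formula space at most $cn/q^{k+1}$. By part 2 of Theorem 2.2 and (P2), there is a black-white pebbling in time $O(2^q)$ and space $O(cn/q)$. For small $c$ this space is at most $m/20$. The time must then be at least $m(5q/16)^q$, which is a contradiction for large $n$. ∎

## 9 Concluding Remarks

**The substitution exponent.** For PCR, Theorem 2.5 shows that Theorem 2.1 is optimal up to a constant factor. For $\mathfrak R(k)$ with $k\ge6$, the best exponent valid for all formulas and all $k$-non-authoritarian functions lies between $3/2$ and $2$.

**Open Question 1.** *What is this exponent? Is it greater than $1$ for $2\le k\le5$?*

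The formulas of Section 7 are very large compared with their space. They also depend on the index function having fewer regions than pointer values, and we know of no analogous cover for parity.

**Open Question 2.** *Does parity substitution give $VarSp(F\vdash0)\le s\log^{O(1)}s$ for every $F$, where $s$ is the $\mathfrak R(k)$ space of the substituted formula?*

**The remaining logarithms.** Substituted pebbling formulas always have resolution space $O(n/\log n)$. Theorem 2.4 is a factor of $\log^{k+2}n$ short of this.

**Open Question 3.** *Can such formulas require formula space $\Omega(n/\log n)$ in $\mathfrak R(k)$ for every fixed $k$?*
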